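\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}
\newcommand{\roi}{\mathcal O}\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cZ}{\mathcal Z}\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}\newcommand{\cT}{\mathcal T}
\newcommand{\fP}{\mathfrak P}\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}\newcommand{\fs}{\mathfrak s}
\newcommand{\bG}{\mathbf G}\newcommand{\bL}{\mathbf\Gamma}
\newcommand{\vx}{\mathsf x}\newcommand{\vy}{\mathsf y}\newcommand{\vz}{\mathsf z}
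\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Bad}{Bad}

\begin{document}
\title{The Logarithmic Chowla and Sarnak\\ Conjectures in Number Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K$ be a number field of degree $d$. We prove that, under logarithmic
averaging over balls, the Liouville function on the integers of $K$ has the
statistics of fair coin tosses. The M\"obius function has the statistics of the
square-free process of Cellarosi and Vinogradov [\emph{J. Mod. Dyn.} 7 (2013),
461--488] decorated with independent signs. This is the logarithmic Chowla
conjecture of every order over $K$. In particular, the M\"obius function of $K$
is logarithmically orthogonal to every $\Z^d$-action of zero topological
entropy. The results are unconditional.
\end{abstract}

\section{Introduction}

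How random is the M\"obius function? One can ask this in any number field, and
one can ask it separately about the zeros and about the signs. Let $K/\Q$ have
degree $d$ and ring of integers $\roi$. For $a\ne0$ put $\lambda(a)=(-1)^m$,
where $m$ counts the prime ideal factors of $(a)$ with multiplicity. Put
$\mu(a)=\lambda(a)$ if $(a)$ is square-free, and $\mu(a)=0$ otherwise. The values
at $0$ play no role. Identify $\roi$ with $\Z^d$, and let $B_x$ be the ball of
radius $x$ for a norm $\|\cdot\|$ on $\R^d$.

The zeros are understood. Extending \cite{CS}, Cellarosi and Vinogradov
\cite{CV} showed that $\mu^2$ is generic along the balls $B_x$ for an ergodic
measure $\Pi$ on $\{0,1\}^\roi$ with pure point spectrum. They pointed to the
signs as the remaining source of randomness, and to the conjectures of Chowla
and Sarnak \cite{Sarnak}, which describe the signs when $K=\Q$. We prove both
conjectures, with logarithmic averages, for every $K$.

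Write
\[
\E^{\log}_{a\in B_x}u(a)=\sum_{0\ne a\in B_x}\frac{u(a)}{\|a\|^d}\Big/
\sum_{0\ne a\in B_x}\frac1{\|a\|^d}.
\]
A sequence indexed by $\roi$ is \emph{logarithmically generic} for a measure if
every finite pattern has, for these averages, a limiting frequency equal to the
measure of its cylinder. Let $\Pi^\pm$ be the measure on $\{-1,0,1\}^\roi$
obtained by multiplying a sample of $\Pi$ by independent fair signs.

\begin{theorem}[Main Theorem, first version]\label{main1}
Let $K$ be any number field.
\begin{itemize}
\item[(i)] For every $k\ge1$ and all distinct $a_1,\dots,a_k\in\roi$,
\[
\lim_{x\to\infty}\E^{\log}_{a\in B_x}\lambda(a+a_1)\cdots\lambda(a+a_k)=0 .
\]
That is, $\lambda$ is logarithmically generic for the uniform Bernoulli measure.
\item[(ii)] The function $\mu$ is logarithmically generic for $\Pi^\pm$.
\end{itemize}
\end{theorem}

For $K=\Q$, part (i) is due to Tao \cite{Tao} when $k=2$ and to Tao and
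Ter\"av\"ainen \cite{TT} when $k$ is odd. The preprint \cite{OpenAI} removes the
logarithmic weight when $k=2$. By \cite[Proposition 1.7]{MRTTZ}, all orders over
$\Q$ follow if $\lambda$ is Gowers uniform on almost all intervals of length
$(\log X)^a$ near $X$, for every $a>0$. That paper proves uniformity for length
$X^\eps$. For linear phases, Pilatte \cite{Pilatte} reaches
$\exp((\log X)^{2/5+\eps})$, and Walsh \cite{Walsh2} reaches, under GRH, all
lengths that exceed every power of $\log X$. Over general $K$, Sun \cite{Sun}
proved orthogonality to nilsequences on long boxes. Our proof treats all fields
at once and does not use these theorems. It has three steps.

First, we show that $\lambda$ is orthogonal to nilsequences on almost all windows
longer than every power of $\log X$ (Theorem \ref{th:long}). As in
\cite{MRT,MRTTZ}, Elliott's inequality relates the nilsequences attached to
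different windows. As in \cite{Walsh1,Walsh2,Pilatte}, we lift them to longer
windows one prime at a time. The new point is to lift along a random sequence of
primes. A telescoping entropy bound shows that almost all relations survive the
whole process, so no expansion estimate, and hence no GRH, is needed.

Next, we show that the Gowers norms of $\lambda$ on windows of length
$(\log X)^a$ do not depend on $a$, and therefore vanish (Theorem
\ref{th:short}). Here we must dilate by primes much larger than the window. We
control these dilations by polynomial extrapolation in the number of small prime
factors.

In the third step, the entropy decrement argument of \cite{Tao,TT} turns local
uniformity into the vanishing of correlations (Theorem \ref{main2}).

The Main Theorem has the following consequences.

\begin{corollary}\label{cor}
\begin{itemize}
\item[(i)] Let $T$ be a continuous action of $\roi\cong\Z^d$ on a compact metric
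space $Y$, with zero topological entropy. For all $f\in C(Y)$ and $y\in Y$,
\[
\lim_{x\to\infty}\E^{\log}_{a\in B_x}\mu(a)f(T^ay)=0,
\]
and the same holds for $\lambda$.
\item[(ii)] Theorem \ref{main1} holds with ordinary averages over $B_x$, as
$x\to\infty$ outside a set of logarithmic density zero.
\end{itemize}
\end{corollary}

Over $\Q$, Frantzikinakis and Host \cite{FH} proved (i) for systems with
countably many ergodic measures. We obtain no rate of convergence, and we do not
prove that the exceptional set in (ii) can be removed.

Section \ref{sec:ex} gives an example and Section \ref{sec:bg} collects the
tools. Sections \ref{sec:major} and \ref{sec:long} contain the first step,
Section \ref{sec:short} the second, and Section \ref{sec:corr} the third.

\section{An Example: Sign Patterns in the Gaussian Integers}\label{sec:ex}

Take $\roi=\Z[i]$. By Theorem \ref{main1}, each of the $16$ sign patterns of
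$\lambda$ on $\{a,a+1,a+i,a+1+i\}$ has logarithmic frequency $1/16$. For $\mu$,
none of these patterns occurs, because one of the four points is divisible by
$2$. The five points $a,a\pm1,a\pm i$ are all square-free with frequency
\[
c_5=\frac14\prod_{p\equiv1\,(4)}\Big(1-\frac5{p^2}\Big)^2
\prod_{p\equiv3\,(4)}\Big(1-\frac5{p^4}\Big)\approx0.1303,
\]
as computed in \cite{CV}. Each of the $32$ sign patterns of $\mu$ on these points
thus has logarithmic frequency $c_5/32$.

Dilation by rational primes is of no use here, since the densities $p^{-2}$ of
their multiples are summable. We dilate by Gaussian primes in a thin sector
about the positive real axis. These nearly preserve the logarithmic average, and
the reciprocals of their norms have infinite sum.

\section{Background}\label{sec:bg}

Throughout, $X\to\infty$ along a sequence and $\cL=\log X$. Objects not called
fixed may depend on $X$, and we pass to subsequences freely. We write
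$e(u)=e^{2\pi iu}$. For the sieve bounds, the van der Corput estimates and Weil's
bound, see \cite{IK}.

\subsection{Prime Elements}

For $x\in K_\R=\R^{r_1}\times\mathbb C^{r_2}$, let $|x|$ be the largest modulus of
a coordinate and $N(x)$ the absolute value of the norm. Let $\Omega$ be the unit
ball. Normalize $dx$ so that $\roi$ has covolume one, and put
$d^\times x=dx/N(x)$. We call $x$ \emph{balanced} if $|x||x^{-1}|=O(1)$. A
\emph{window} is a set $I=x+h\Omega$ with $h$ balanced and $|h|\to\infty$. The
average over $\roi\cap I$ is written $\E_{n\in I}$.

Fix $0<\tau\le1/10$ and an integer $r_0\ge1$, with $r_0=1$ until Section
\ref{sec:corr}. Consider the $p\in\roi$ such that $N(p)$ is a rational prime,
$p\equiv1\bmod r_0$, and $\big|p/|p|-1\big|\le\tau$. Keep one element of each
norm, and call the resulting set $\fP$. By Hecke's equidistribution theorem
\cite{Hecke}, for large $P$ it has $\asymp_{\tau,r_0}P^d/\log P$ elements with
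$P\le|p|<2P$. The \emph{mass} of $\cP\subset\fP$ is
$m(\cP)=\sum_{p\in\cP}1/N(p)$. We have $\lambda(pn)=-\lambda(n)$.

Elliott's inequality, the dual of the Tur\'an--Kubilius inequality, states that
for $|u|\le1$, a window $I=x+h\Omega$ and a small $c=c(d)>0$,
\begin{equation}\label{elliott}
\sum_{p\in\fP,\ |p|\le|h|^c}\frac1{N(p)}
\big|\E_{n\in I/p}u(pn)-\E_{n\in I}u(n)\big|^2\ll1 .
\end{equation}

Coefficients of polynomials on $K_\R^k$ refer to an integral basis. A polynomial
is \emph{integral} if its coefficients are integers. By expanding about an
integer point one sees the following.
\begin{itemize}
\item[(P)] A polynomial of bounded degree and denominator $D$ which is $O(1)$ on
a ball of radius $T$ is constant, once $T/D$ is large enough.
\end{itemize}
Put $V_ag(n)=g(an)$. If $V_ag$ is integral and $\deg g<s$, then $g$ has
denominator dividing $N(a)^s$ and integral constant term.

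\subsection{Nilsequences}

Let $G/\Gamma$ be a fixed nilmanifold, with $G$ connected and simply connected.
Let $G=G_0=G_1\supset\dots\supset G_s=\{1\}$ be a filtration by connected rational
subgroups; we say that the degree is less than $s$. We use exponential
coordinates in a rational basis adapted to the filtration. After scaling the
basis and passing to a finite cover, the group law has integer coefficients and
$\Gamma$ is the set of integer points.

Let $\bG$ be the group of polynomial maps $K_\R^k\to G$ whose homogeneous part of
degree $i$ has values in $G_i$. Let $\bL\subset\bG$ be the lattice of integral
maps. A \emph{nilsequence} is a function $n\mapsto F(g(n)\Gamma)$ with $g\in\bG$
and $F$ a fixed Lipschitz function. If $\gamma\in\bG$ has denominator $D$, then
$\gamma(n)\Gamma$ has period $D^{O(1)}$.

Let $g$ have values in a connected rational subgroup $L$. It is \emph{irrational}
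in $L$ on $I$ if there is no fixed nonzero rational character
$\eta\colon L\to\R$ for which, along a subsequence, $\eta\circ g$ is an integral
polynomial plus a polynomial bounded on $I$. The next lemma is the limiting form
of the equidistribution and factorization theorems of Green and Tao
\cite[Theorems 8.6 and 10.2]{GT2}, for boxes with equal sides.

\begin{lemma}\label{lem:GT}
Let $I$ be a convex set whose inradius tends to infinity and is comparable to its
diameter, and let $g\in\bG$. Along a subsequence $g=\epsilon g'\gamma$ in $\bG$,
where $\epsilon$ is bounded on $I$, $\gamma$ has bounded denominator, and $g'$ is
irrational on $I$ in a fixed subgroup $L$. For any such factorization and any
convex $I'\subset I$ of comparable volume,
\[
\E_{n\in I'}F(g(n)\Gamma)=
\E_{n\in I'}\int_{L\gamma(n)\Gamma/\Gamma}F(\epsilon(n)y)\,dy+o(1).
\]
\end{lemma}

We also use the inverse theorem \cite{GTZ}: a $1$-bounded function on a cube with
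Gowers $U^s$ norm at least $\delta$ has correlation $\gg_\delta1$ with a
nilsequence of degree less than $s$, where $(G/\Gamma,F)$ comes from a finite list
depending on $\delta$. The case of $\Z^d$ follows from that of $\Z$ by a Freiman
embedding. In the converse direction, the value of such a nilsequence at one
vertex of an $s$-dimensional parallelepiped is uniformly approximable by a fixed
finite sum of products of bounded functions of the other vertices; see
\cite[Section 11]{GT1} and \cite[Section 6]{GT2}. Hence Gowers uniform functions
are orthogonal to nilsequences.

\begin{lemma}\label{lem:generic}
Fix $c>0$. Let $I\subset K_\R^k$ be a cube of side $T\ge P^{1+c}$, where
$P\to\infty$, and let $b_p\in\roi^k$. For all but a proportion $o(1)$ of the
$p\in\fP$ with $P\le|p|<2P$,
\[
\E_{n\in I,\ n\equiv b_p\,(p)}F(g(n)\Gamma)=\E_{n\in I}F(g(n)\Gamma)+o(1).
\]
\end{lemma}

\begin{proof}
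Factor $g$ as in Lemma \ref{lem:GT}. It suffices to show that $g'(b_p+p\,\cdot)$
is irrational on $(I-b_p)/p$ for almost all $p$. So let $\phi$ be a real
polynomial such that $\phi(b_p+p\,\cdot)$ is integral plus bounded for a positive
proportion of $p$. We show, by induction on its degree $i\ge1$, that $\phi$ is
integral plus bounded on $I$.

Let $\alpha$ be the top homogeneous part of $\phi$. For the primes in question,
$V_p\alpha$ is within $\eps\ll(P/T)^i$ of an integral form. Some line $a+\Z$
contains $\gg P/\log P$ of them. The map $j\mapsto V_{a+j}\alpha$ is a polynomial
of degree $i$ with leading coefficient $\alpha$. Vinogradov's lemma
\cite[Section 2]{MSTT} says that if a polynomial of degree $i$ is within $\eps$ of
$\Z$ on a proportion $\delta$ of an interval of length $P$, then either
$\delta\ll\eps$, or its leading coefficient is within
$\delta^{-O(1)}\eps P^{-i}$ of a rational of denominator $\delta^{-O(1)}$. Thus
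$\alpha=\beta+\alpha'$, where $\beta$ has denominator $(\log P)^{O(1)}$ and
$\alpha'\ll(\log P)^{O(1)}T^{-i}$.

Now $V_p\beta$ is within $P^{-c/2}$ of an integral form, so it is integral. Since
$N(p)$ is a large prime, $\beta$ is integral. It follows that
$V_p\alpha'\ll\eps$, so $\alpha'\ll T^{-i}$. Subtracting
$\beta+\alpha'(\cdot-n_0)$ from $\phi$, with $n_0\in I$, preserves the hypothesis
and lowers the degree.
\end{proof}

\section{Major Arcs}\label{sec:major}

A \emph{packet} is a subset $\cP$ of $\fP\cap p_0(1+\Omega/\cL)$, where $P=|p_0|$
satisfies
\[
\log P/\log\cL\to\infty,\qquad \log P=o(\cL),\qquad |\cP|\ge P^d\cL^{-O(1)} .
\]
Note that $\cL^{O(n)}=X^{o(1)}$ whenever $n\ll\cL/\log P$. Given $R$, we write
$I_x=x(1+\Omega/R)$. The norm of a measure is its total variation.

\begin{prop}\label{prop:major}
Let $y$ be balanced, let $|y|$ and $R$ be $X^{1+o(1)}$ with $|y|/R\to\infty$, and
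let $r=X^{o(1)}$ be a positive integer. Let $\Theta(u,n)$ be a $1$-bounded function
on $(1+\Omega/R)\times\roi/r$ which is $X^{O(1)}$-Lipschitz in $u$ and, for each
$u$, is a nilsequence in $n$. Let $w$ be a probability measure on
$y(1+\Omega/20)\times(\roi/r)^\times$. Suppose that
\begin{equation}\label{invariant}
\E_{p,p'\in\cP}\|w-(p/p')w\|=o(1)
\end{equation}
for a packet $\cP$ coprime to $r$, where $p/p'$ multiplies both coordinates. Then
\begin{equation}\label{majorsum}
\int\E_{n\in I_x}\lambda(n)\Theta(n/x,n/v)\,dw(x,v)=o(1).
\end{equation}
\end{prop}

We need two lemmata. For $|u-1|\le1/2$ put $e_t(u)=e(\langle t,\log u\rangle)$. In
this section $W$ is a fixed smooth function supported in that region.

\begin{lemma}\label{lem:vdc}
For each fixed $\theta>0$ there is $c>0$ with the following property. If $y$ is
balanced, $X^\theta\le|y|\le X^{1/\theta}$, $|t|\le X^{1/\theta}$ and $D\le X^c$,
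then
\[
\sum_{n\equiv b\,(D)}\frac{(We_t)(n/y)}{N(n)}
=D^{-d}\Big(\int We_t\,d^\times u+O(X^{-c})\Big).
\]
\end{lemma}

\begin{proof}
Rescale by $D$, and put $Y=|y|/D$. If $|t|\le Y^{1/2}$, compare the sum with the
integral. Otherwise the integral is $O(Y^{-1/2})$. Choose $j\ge1$ with
$Y^{-3/2}\le|t|Y^{-j}\le Y^{-1/2}$. The $j$-th derivative of the phase at $n$ in
direction $h$ is $\pm(j-1)!\langle t,(h/n)^j\rangle$. As a polynomial in $h$ it has
size $\asymp|t|Y^{-j}$, since different places involve different variables. We can
therefore cut the range into $O(1)$ pieces, on each of which the derivative has
this size in some bounded direction $h\in\roi$. Van der Corput's $j$-th derivative
test along lines (Kusmin--Landau if $j=1$) saves a power of $Y$.
\end{proof}

\begin{lemma}\label{lem:halasz}
Let $r=X^{o(1)}$, let $\chi$ be a character of $(\roi/r)^\times$, and let $\rho$ be
a bounded function on $\roi/r$ with $\rho(vn)=\chi(v)\rho(n)$ for all invertible
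$v$. Let $y$ be balanced, $X^{1/2}\le|y|\le X^2$ and $|t|\le X^{O(1)}$. If
\[
\Big|\sum_n\lambda(n)\rho(n)\frac{(We_t)(n/y)}{N(n)}\Big|\gg1,
\]
then, along a subsequence, $\chi^2=1$ and the norm of the conductor of $\chi$ tends
to infinity.
\end{lemma}

\begin{proof}
Put $\delta=\prod_{\fp|r}(1-1/N\fp)$, and let $\zeta_r$ be $\zeta_K$ without the
Euler factors at $r$. Mertens' estimates give $\delta\gg1/\log\cL$, and
$\zeta_r(1+\sigma)\asymp\delta/\sigma$ for $0<\sigma\le1/\log\cL$. Below, $\fa$ is
always coprime to $r$.

Write $(n)=\fs\fa$ with $\fs\mid r^\infty$. We have $\sum_\fs1/N\fs=1/\delta$, and
by Rankin's trick the $\fs$ with $N\fs>X^{1/10}$ contribute $o(1)$. So a single
$\fs$ with $N\fs\le X^{1/10}$ contributes $\gg\delta/N\fs$. For the corresponding
$n$ we have $\rho(n)=\chi(n/n_0)\rho(n_0)$, where $n_0$ is one of them.

Sum first over the generators $n$ of $\fs\fa$, using Poisson summation for
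$\roi^\times\subset K_\R^\times$, and detect the class of $\fa$ by class group
characters. This expresses the weight of $\fa$ as an integral of unitary Hecke
characters $\Psi(\fa)$ with finite part $\chi$. The infinite parts run over a coset
of the annihilator of $\roi^\times$. The coefficients have total mass $O(1/N(y))$
and decay rapidly away from the frequency $t$. The weight vanishes for
$N\fa>Y=2^dN(y)/N\fs$. Hence some $\Psi$, with archimedean parameters $X^{O(1)}$,
satisfies
\[
\Big|\sum_{N\fa\le Y}\lambda\Psi(\fa)\Big|\gg\delta Y .
\]
Let $Z(z)=\sum\lambda\Psi(\fa)N\fa^{-z}$. The coefficients of $Z'/Z$ are bounded by
$d$ times the von Mangoldt function. So Hal\'asz's theorem, in the form
\cite[Theorem 1.1]{GHS}, bounds the last sum by a constant times
\[
\frac Y{\log Y}\int_{1/\log Y}^1\max_{|u|\le(\log Y)^d}|Z(1+\sigma+iu)|
\frac{d\sigma}\sigma+\frac{Y(\log\log Y)^d}{\log Y}.
\]
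Since $|Z|\le\zeta_r(1+\sigma)$, there are $\sigma\asymp1/\cL$ and $u$ with
$|Z(1+\sigma+iu)|\gg\zeta_r(1+\sigma)$. Absorb $N^{-iu}$ into $\Psi$. Then
\begin{equation}\label{pretend}
\sum_{\fp\nmid r}\frac{1+\re\Psi(\fp)}{N\fp^{1+\sigma}}=O(1).
\end{equation}
As $1-\re\Psi^2\le4(1+\re\Psi)$, we get
$|\sum\Psi^2(\fa)N\fa^{-1-\sigma}|\gg\delta\cL$.

Comparison with $\zeta_r$ shows that the terms with
$N\fa\notin[X^\theta,X^{1/\theta}]$ contribute $O(\theta\delta\cL)$. Suppose that
$\chi^2\ne1$, or that the infinite part of $\Psi$ leaves every compact set. Then
each smooth dyadic piece of the remaining range contributes $o(\delta)$. Indeed,
represent each ideal class by a prime of norm at most $\cL^2$ not dividing $r$,
pass to generators with a smooth partition of unity for the units, and apply Lemma
\ref{lem:vdc}. The main term is $O(\delta)$ times the mean of $\chi^2$ times an
oscillatory integral. For small $\theta$ this is a contradiction.

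So $\chi^2=1$ and the infinite part is bounded. If the conductor were bounded too,
$\Psi$ would be induced from a compact family of primitive characters. Their
$L$-functions do not vanish on $\re z=1$. The left side of \eqref{pretend} would
then be at least $\log\cL-O(\log(2/\delta))$, which tends to infinity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:major}]
Let $\T=K_\R/10\roi$. The compact group $\mathbf H=\T\times(\roi/r)^\times$ acts on
$\T\times\roi/r$. For $n$ near $y$ write $[n]_y=(\log(n/y),n\bmod r)$, and regard
$w$ as a measure on $\mathbf H$ in the same way.

Replace the normalized indicator of $1+\Omega/R$ by an $X^{O(1)}$-Lipschitz
function $\kappa\ge0$, changing it only on a boundary layer of relative volume
$o(1)$. Put $k(\log u,n)=\kappa(u)\Theta(u,n)$. Take $W\ge0$ equal to $1$ on
$1+\Omega/10$ and supported in $1+\Omega/4$. Up to $o(1)$, the left side of
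\eqref{majorsum} is $\int\Xi\,dw$, where
\[
\Xi(h)=\sum_n\lambda(n)\frac{W(n/y)}{N(n)}k(h^{-1}[n]_y).
\]
This function is bounded, and $X^{O(1)}$-Lipschitz along $\T$. So we may smooth $w$
along $\T$ at a scale $X^{-C}$. Call the resulting density $w$ again.

\emph{A sparse spectrum.} Use $|\sqrt a-\sqrt b|^2\le|a-b|$, Parseval's identity,
\eqref{invariant} and the smoothing. They show that $\sqrt w$ is within $o(1)$ in
$L^2$ of its projection to the characters $\chi$ which have frequency at most
$X^{C+1}$ on $\T$ and satisfy
$\E_{p,p'}|\chi([p]_{p_0})-\chi([p']_{p_0})|^2\le1/4$. Let $A$ be the squared modulus
of this projection. Then $A\ge0$, $\|A-w\|_1=o(1)$, and $\widehat A$ is supported in
\[
\cT=\{\chi:\ \text{the frequency is at most }T=2X^{C+1},\
|\E_{p\in\cP}\chi([p]_{p_0})|\ge1/2\}.
\]
Let $a,a'$ be independent products of $j=\lceil(C+2)\cL/\log P\rceil$ random elements
of $\cP$. Each value has probability at most $j!/|\cP|^j$. Summing over characters
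against a Fej\'er kernel gives
\[
4^{-j}|\cT|\ll(rT)^d\,\mathbb P\big(|a/a'-1|\ll1/T\big)
\ll r^dj!\,\frac{(2P)^{dj}}{|\cP|^j}.
\]
Hence $|\cT|=X^{o(1)}$. We are left with $\sum_n\lambda(n)W(n/y)\psi([n]_y)/N(n)$,
where
\[
\psi=A*k=\sum_{\chi\in\cT}\widehat A(\chi)k_\chi,\qquad k_\chi=\chi*k .
\]
Here $|\widehat A|\le1$, $k_\chi\ll1$ and $k_\chi(h\,\cdot)=\chi(h)k_\chi$. Also
$|\psi|\le A_0=A*\kappa$, a trigonometric polynomial on $\T$ with $X^{o(1)}$ bounded
coefficients.

\emph{Two large prime factors.} Fix a large $M$. For a small fixed $\theta$, choose
disjoint sets $\cQ_1,\cQ_2$ of mass at least $M$, consisting of primes of size between
$X^\theta$ and $X^{1/10}$, taken from $\fP$ with $\tau=1/10$. Give $n$ the weight
$W(n/y)A_0([n]_y)/N(n)$. By Lemma \ref{lem:vdc}, the multiples of any one or two of
these primes have the expected weight. So the number of divisors of $n$ in $\cQ_i$,
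divided by $m(\cQ_i)$, differs from $1$ by $O(M^{-1/2})$ in the weighted $L^2$ norm.

We insert both ratios, at a cost $O(M^{-1/2})$, and write $n=q_1q_2m$. Cut each
$\cQ_i$ into cells of relative diameter $1/M$. At the same cost we keep only cells of
mass $\gg_M1/\cL$, and replace $W(n/y)$ by $W(m/y')$, where $y'=y/(Q_1Q_2)$ and $Q_i$
is a point in the cell of $q_i$. What remains is an average of quantities bounded by
\begin{equation}\label{three}
\sum_{\chi\in\cT}\big|\E_{q_1}\chi([q_1]_{Q_1})\big|\,
\big|\E_{q_2}\chi([q_2]_{Q_2})\big|\,
\Big|\sum_m\lambda(m)\frac{W(m/y')}{N(m)}k_\chi([m]_{y'})\Big|,
\end{equation}
where $q_i$ runs over its cell with weight proportional to $1/N(q_i)$.

We have $\sum_{\chi\in\cT}|\E_q\chi([q]_Q)|^2\ll_M1$. This is a Hal\'asz--Montgomery
inequality for primes, in the spirit of \cite{MR}. By duality it suffices to show
$\E_q|\sum c_\chi\chi([q]_Q)|^2\ll_M\sum|c_\chi|^2$. Majorize the cell by $W(n/Q)$
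times a Selberg sieve weight, of level a small power of $X$, on the $n$ coprime to $r$.
This weight has mean $O_M(1/\cL)$. Apply Lemma \ref{lem:vdc}. The main term is bounded
as required by Parseval's identity. The error is negligible because $|\cT|=X^{o(1)}$.

\emph{The last factor.} It remains to show that the last factor of \eqref{three} is
$o(1)$ uniformly. Write $k_\chi(u,n)=e(\langle t,u\rangle)\rho(n)$. If that factor is
$\gg1$, Lemma \ref{lem:halasz} shows that the finite part of $\chi$ is quadratic and is
nontrivial at an odd prime $\mathfrak l$ with $N\mathfrak l\to\infty$. Away from the
multiples of $\mathfrak l$, the function $\rho$ is then the quadratic character modulo
$\mathfrak l$ times a function of the other Chinese remainder components. By Weil's
bound, every fixed Gowers norm of $\rho$ on $\roi/r$ is $o(1)$. But $\rho$ is an average
of bounded multiples of the nilsequences $\Theta(u,n/v)$. Hence $\E|\rho|^2=o(1)$, a
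contradiction.
\end{proof}

\section{Windows Longer than Every Power of $\log X$}\label{sec:long}

\begin{theorem}\label{th:long}
Let $y$ be balanced with $|y|=X$. Let $\log H/\log\cL\to\infty$, $\log H=o(\cL)$ and
$R=X/H$. For every fixed $(G/\Gamma,F)$,
\[
\int_{y(1+\Omega/20)}\sup_{g\in\bG}
\big|\E_{n\in I_x}\lambda(n)F(g(n)\Gamma)\big|\,d^\times x=o(1).
\]
\end{theorem}

Throughout this section we assume that the theorem fails, with $|F|\le1$. We shall
construct a counterexample to Proposition \ref{prop:major}. Write $c(x,g)$ for the
inner average.

\subsection{Heavy Vertices}

The reductions in this subsection follow ideas of \cite{MRTTZ}. For the moment let $g$
be any polynomial of bounded degree. After replacing $G$ by $G\times\R$, we may assume
that $F$ transforms by a nontrivial character under a rational central subgroup
$Z\cong\R$. Among such counterexamples choose one with $\dim G$ least. Expand $F$ in a
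Fourier series along the center, keep one term, and divide by the identity component of
the kernel of its character. By minimality, the center is $Z$.

Call $g$ \emph{$M$-generic} on $I$ if there is no nonzero character $\eta$ of $G/Z$, with
integer coefficients of size at most $M$, such that $\eta\circ g$ is within $M$ of an
integral polynomial on $I$. If $g$ is not $M$-generic, then $g=\epsilon g'\gamma$ with
$\epsilon$ bounded, $\gamma$ of bounded denominator, and $g'$ valued in
$\ker\eta\supset Z$. Pass to windows shorter by a constant factor, and to a residue class
of bounded modulus. This freezes $\epsilon$ and $\gamma\Gamma$ and leaves a nilsequence on
$\ker\eta$. The residue class is detected by linear phases, which can be absorbed into
$Z$. By minimality, such $g$ have correlation $\gg1$ only for a set of $x$ of measure
$o(1)$.

So there is a fixed $\theta>0$ such that, for every fixed $M$, the $x$ admitting an
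$M$-generic $g$ with $c(x,g)>3\theta$ have measure at least $\theta$. We have used $Z$ to
make $c(x,g)$ positive.

If the degrees are at most $s_0$, let $G_i$ be the $\lceil i/s_0\rceil$-th term of the
lower central series. Then $\bG$ contains our polynomials and is preserved by
automorphisms of $G$. Fix a right-invariant Riemannian metric $d_G$, and put
\[
d_x(g,g')=\sup_{u\in I_x}d_G(g(u),g'(u)).
\]
All the spaces $(\bG,d_x)$ are isometric, by affine substitutions. The metric descends to
$\bG/\bL$.

A \emph{vertex} is a pair $(x,g\bL)$ with $x\in K_\R^\times$. We measure sets of vertices
by $d^\times x$ times Haar measure, normalized on the unit ball of $(\bG,d_x)$. Put
$V_p(x,g\bL)=(x/p,(V_pg)\bL)$. These maps commute. On fibers they are coverings, of degree
a bounded power of $N(p)$, which locally preserve distance and measure. If $p\ne q$ lie in
$\fP$, then $V_p^{-1}\bL\cap V_q^{-1}\bL=\bL$. Counting preimages gives
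\begin{equation}\label{diamond}
V_p\vy=V_q\vy'\ \Longrightarrow\
\text{there is a unique $\vz$ with }V_q\vz=\vy,\ V_p\vz=\vy'.
\end{equation}
We shall use the following rigidity property.
\begin{itemize}
\item[(R)] Suppose that $\epsilon g=g\gamma$, that $d_x(\epsilon,1)$ is less than a small
constant, that $\gamma(0)\in\Gamma$, and that the denominator of $\gamma$ is much smaller
than the inradius of $I_x$. Then $\epsilon=\gamma=1$.
\end{itemize}
Indeed, if both have values in $G_i$, they agree modulo $G_{i+1}$. By (P) their common
value is constant. It is a small lattice point, so it is trivial.

\begin{lemma}\label{lem:list}
Fix $M$ large enough. Let $x$ be balanced with $|x|/R\to\infty$. Consider the cosets $g\bL$
such that, for some $x'\in I_x$, $g$ is $M$-generic on $I_{x'}$ and $|c(x',g)|\ge\theta$.
They are covered by $O(1)$ unit balls for $d_x$.
\end{lemma}

\begin{proof}
By Bessel's inequality, there are $O(1)$ of the functions $1_{I_{x'}}F(g\,\Gamma)$ such that
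each of the others has correlation $\gg1$ with one of them. There are finitely many cosets
$\gamma\bL$ of given denominator. So by compactness it suffices to prove the following. If
$g_1,g_2$ give correlated functions and are $M$-generic with $M\to\infty$, then along a
subsequence $g_2=\epsilon\,\alpha(g_1)\gamma$, with $\epsilon$ bounded, $\alpha$ a fixed
automorphism, and $\gamma$ of bounded denominator.

If $G=Z$, apply Lemma \ref{lem:GT} to $g_1-g_2$. Otherwise $Z\subset[G,G]$, and we apply it
to $(g_1,g_2)$. By genericity, $L\subset G\times G$ projects onto both factors. Its
intersection with either factor is a connected normal subgroup, so it is trivial or contains
$Z$. In the latter case $F\otimes\overline F$ has mean zero on every translate of an
$L$-orbit, contrary to the correlation. Thus $L$ is the graph of a rational automorphism
$\alpha$.
\end{proof}

Fix such an $M$. Let $y'$ be balanced with $RH^{1/2}\le|y'|\le X$, and let
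$\theta'\ge\theta$. The \emph{heavy set} $S(y',\pm,\theta')$ consists of the vertices
$(x,g\bL)$ such that $x\in y'(1+\Omega/20)$, $g$ is $M$-generic on $I_x$, and
$\pm\re c(x,g)>\theta'$. Heavy sets have volume $O(1)$ by Lemma \ref{lem:list}. Small balls
embed in $\bG/\bL$ by (R), so $S(y,+,2\theta)$ has volume $\gg1$.

\subsection{Uniqueness of Lifts}

Let $S_1$ be a heavy set and let $\cP$ be a packet with $\log P=o(\log H)$. Put
$\Delta=|\cP|\cL^{-40}$ and
\[
S_{j+1}=\{\vz:\ V_p\vz\in S_j\text{ for at least $\Delta$ primes }p\in\cP\}.
\]
In this subsection a \emph{ball} has radius $\varrho=\cL^{-2}$. Centers are taken from a
countable dense set, and all choices are made measurably.

\begin{lemma}\label{lem:lifts}
The following hold for $1\le j\le\cL$.
\begin{itemize}
\item[(a)] For every $x$, the cosets $\xi$ with $(x',\xi)\in S_j$ for some $x'\in I_x$ are
covered by $N_j=\cL^{O(j)}$ balls for $d_x$.
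\item[(b)] To each $\vz\in S_j$ one can assign a set $E_j(\vz)$ of fewer than $\Delta$
primes, so that $V_p$ is injective on $\{\vz\in S_j:p\notin E_j(\vz)\}$.
\item[(c)] To each $(\vy,q)\in S_j\times\cP$ one can assign a vertex $\mathsf s(\vy,q)$ and a
set $\Bad(\vy,q)$ of fewer than $\Delta$ primes, with the following property. If $p\ne q$,
and $\vy=V_q\vz$ and $\vy'=V_p\vz$ lie in $S_j$, then
\[
p\in\Bad(\vy,q),\quad q\in\Bad(\vy',p),\quad \vz=\mathsf s(\vy,q),\quad
\text{or}\quad\vz=\mathsf s(\vy',p).
\]
\end{itemize}
\end{lemma}

\begin{proof}
All the windows $I_x$ that occur have inradius at least $H^{1/3}(P/2)^{j-1}$. Put
$\ell=\lfloor c(j+\log H/\log P)\rfloor$ with $c$ small and fixed. Then $\ell\to\infty$ and
$\ell\varrho\to0$. Call $g\bL$ and $\epsilon g\gamma\bL$ \emph{$p$-linked} if
$d_x(\epsilon,1)\le2\varrho$ and $\gamma\in V_p^{-1}\bL\smallsetminus\bL$. If two cosets have
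$V_p$-images in one ball, they are $p$-linked or within $2\varrho$ of each other.

A \emph{chain} is a sequence of $\ell$ successive links with distinct primes. Suppose that two
chains start at $g\bL$ and end in the same ball. Then $\epsilon g=g\gamma$, where
$\epsilon=o(1)$ and
\[
\gamma=\gamma_1\cdots\gamma_\ell\,\gamma_0\,(\gamma_1'\cdots\gamma_\ell')^{-1},
\qquad\gamma_0\in\bL .
\]
Here $\gamma\in V_a^{-1}\bL$, where $a$ is the product of the primes that occur. So its
denominator is $P^{O(\ell)}$, and $\gamma=1$ by (R). If a prime $p$ occurred in only one chain,
its factor would lie in $V_p^{-1}\bL\cap V_{a/p}^{-1}\bL=\bL$, which is false. Thus the two
chains use the same set of primes. Since $(\Delta/4)^{\ell-1}/\ell!\ge P^{\ell/2}$, while
$P^{O(1)}\cL^{O(j)}=P^{o(\ell)}$, we obtain:
\begin{itemize}
\item[($*$)] Chains from one point, realizing $(\Delta/4)^{\ell-1}$ different sequences of
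primes, cannot all end in a union of $P^{O(1)}\cL^{O(j)}$ balls.
\end{itemize}

(a) The case $j=1$ is Lemma \ref{lem:list}. Assume (a) for $j$. A \emph{node} is a pair
$(p,b)$, where $b$ is a ball of the cover at $x/p$. A coset $\xi$ is \emph{incident} to it if
$V_p\xi\in b$. The cosets incident to some node are covered by $P^{O(1)}N_j$ balls, so ($*$)
applies to them.

Take a maximal $3\varrho$-separated set $Y$ among the cosets to be covered at level $j+1$. Each
is incident to nodes with at least $\Delta$ different primes; keep one incidence for each
prime. Repeatedly delete cosets with fewer than $\Delta/2$ incidences and nodes with only one.
If $|Y|\Delta/2>|\cP|N_j$, something remains. Each remaining coset is then $p$-linked to
another for at least $\Delta/2$ primes $p$, contrary to ($*$). Hence we can take
$N_{j+1}\ll\cL^{40}N_j$.

(b) Say that two balls of the cover at $x$ \emph{collide at $p$} if they contain distinct
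cosets with the same $V_p$-image. Their centers are then $p$-linked. By (R), no ball collides
with itself. By ($*$), every nonempty subfamily has a member that collides within the subfamily
at fewer than $\Delta$ primes. Remove such members one at a time. Assign each $\vz$ to a ball,
and let $E_j(\vz)$ be the set of primes at which this ball collides with one removed later.

(c) Every nonempty set $\mathcal N$ of nodes contains a node $\mathsf n=(q,b)$ with an incident
coset $\xi_{\mathsf n}$ having the following property. Fewer than $\Delta$ primes occur among
the nodes of $\mathcal N$ that are incident to some coset $q$-linked to $\xi_{\mathsf n}$.
Otherwise we could pass from any incident pair to another, with $\Delta$ choices for the next
prime, contrary to ($*$).

Remove such nodes one at a time. Assign each $(\vy,q)$ to a node $\mathsf n$, and let
$\Bad(\vy,q)$ be the set of primes found when $\mathsf n$ is removed. By (R), at most one
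$V_q$-preimage of $\vy$ is within $2\varrho$ of $\xi_{\mathsf n}$. Call it $\mathsf s(\vy,q)$,
choosing arbitrarily if there is none. In the situation of (c), suppose that the node of
$(\vy,q)$ is removed first and that $p\notin\Bad(\vy,q)$. Then $\vz$ is not $q$-linked to
$\xi_{\mathsf n}$, so $\vz=\mathsf s(\vy,q)$.
\end{proof}

\subsection{Random Lifts}

Let $S_0$ be another heavy set. An \emph{edge of level $j$} is a pair $(\vy,p)$ with
$\vy\in S_{j+1}$, $p\notin E_{j+1}(\vy)$ and $\vx=V_p\vy\in S_j$. It is determined by
$(\vx,p)$. Given a finite measure $m$ on edges, let $\alpha(p|\vx)$ and $\beta(p|\vy)$ be the
conditional densities of $p$ relative to the uniform distribution on $\cP$. Define the
\emph{entropy deficits}
\[
U(m)=\int\log\alpha(p|\vx)\,dm\ge0,\qquad D(m)=\int\log\beta(p|\vy)\,dm\ge0 .
\]

\begin{lemma}\label{lem:start}
One can choose $S_0$, $S_1$, $\cP$ and a probability measure $m_0$ on edges of level $0$ such
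that $U(m_0)+D(m_0)=o(1)$.
\end{lemma}

\begin{proof}
Choose $P_0,P_1$ so that $\log P_0/\log\cL$, $\log P_1/\log P_0$ and $\log H/\log P_1$ tend to
infinity. Let $\tau\to0$ so slowly that the primes of $\fP$ of size between $P_0$ and $P_1$
have mass tending to infinity. They lie in $O(\cL^{d+1})$ cells of relative diameter $1/\cL$.
So, apart from mass $o(1)$, they split into packets.

Fix a small $\eps>0$, and let $(x,g\bL)\in S=S(y',\pm,\theta')$. By \eqref{elliott}, we have
$|c(x/p,V_pg)+c(x,g)|\le\eps^2$ outside a set of primes of mass $O(\eps^{-4})$. Also $V_pg$ is
$M$-generic for all but $O(1)$ primes. Indeed, if the same $\eta$ fails for $p$ and $p'$, then
$\eta\circ g$ is within $M$ on $I_x$ of polynomials $\gamma,\gamma'$ with $V_p\gamma$ and
$V_{p'}\gamma'$ integral. By (P), $\gamma-\gamma'$ is constant. So $\gamma$ is integral,
contrary to the genericity of $g$.

Hence for some packet, all pairs $(\vy,p)\in S\times\cP$ outside a set of measure $o(1)$ satisfy
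\[
V_p\vy\in S'=S(y'/p_0,\mp,\theta'-\eps^2),\qquad p\notin E_1(\vy),
\]
where $E_1$ comes from Lemma \ref{lem:lifts} with $S_1=S$. On these pairs the map
$(\vy,p)\mapsto(V_p\vy,p)$ is injective and preserves measure. So $\vol S'\ge\vol S-o(1)$.

Iterate, starting from $S(y,+,2\theta)$. The centers stay uniformly balanced because
$\tau\to0$, so the volumes stay bounded. Within $O(1/\eps)$ steps we reach a pair with
$\vol S'\le(1+\eps)\vol S$. Let $S_1=S$ and $S_0=S'$, and let $m_0$ be the normalized measure on
the pairs above. They fill a proportion $1-O(\eps)$ of both $S_1\times\cP$ and $S_0\times\cP$.
Since $u\log(1/u)\le1-u$, both deficits are $O(\eps)$. Now let $\eps\to0$ slowly.
\end{proof}

\begin{prop}\label{prop:ray}
Let $J\le\cL-1$. There are random $p,q_0,\dots,q_{J-1}\in\cP$ and random vertices
$\vy_j\in S_{j+1}$, with $V_{q_j}\vy_{j+1}=\vy_j$ and $\vx_j=V_p\vy_j\in S_j$, such that each of
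the following holds up to $o(1)$ in total variation.
\begin{itemize}
\item[(i)] $p$ is uniform and independent of $(\vx_J,q_0,\dots,q_{J-1})$.
\item[(ii)] $p$ is uniform and independent of $(\vy_J,q_0,\dots,q_{J-1})$.
\end{itemize}
\end{prop}

\begin{proof}
Let $m$ have density $f$ relative to a measure of mass at most $1$, and let $m'\le m$ have mass
$\kappa$. With $\log^-f=\max(0,-\log f)\le2\log\cL+\cL^{-2}/f$, we have
\begin{equation}\label{neg}
\int\log^-f\,dm'\le2\kappa\log\cL+\cL^{-2}.
\end{equation}

We construct measures $m_j$ on edges of level $j$, with associated $\alpha_j,\beta_j,U_j,D_j$.
Take two $m_j$-edges $(\vy,p)$ and $(\vy',q)$ which are conditionally independent over their
common lower end $\vx$. This gives a measure $\nu$ with both marginals $m_j$. Given $\vy$, the
pair $(p,q)$ has density $\beta_j(p|\vy)\alpha_j(q|\vx)$.

If $p\ne q$, let $\vz$ be given by \eqref{diamond}. Put $E(\vz)=E_{j+2}(\vz)$ if
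$\vz\in S_{j+2}$, and $E(\vz)=\{p':V_{p'}\vz\in S_{j+1}\}$ otherwise. In both cases
$|E(\vz)|<\Delta$. We \emph{keep} the pair of edges if
\begin{equation}\label{keep}
\alpha_j(p|\vx),\ \alpha_j(q|\vx),\ \beta_j(p|\vy),\ \beta_j(q|\vy')\le\cL^{12},
\end{equation}
and also $p\ne q$ and $p,q\notin E(\vz)$. Then $(\vz,p)$ and $(\vz,q)$ are edges of level $j+1$.
By symmetry they have the same law under the kept part $\nu'$ of $\nu$. This law is $m_{j+1}$.
Let $\kappa_j$ be the discarded mass.

\emph{Little is discarded.} The discarded pairs that satisfy \eqref{keep} have mass
$O(\cL^{-16})$. Indeed, under \eqref{keep}, an event allowing at most $\Delta$ values of $p$ for
each $(\vy,q)$ has mass at most $\cL^{-16}$, and so does the symmetric event. This disposes of
$p=q$ and of the first two cases of Lemma \ref{lem:lifts}(c). If $\vz=\mathsf s(\vy,q)$, it
disposes of $p\in E(\vz)$. Once $p\notin E(\vz)$, the vertex $\vz$ is determined by $(\vy',p)$,
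which disposes of $q\in E(\vz)$. The last case is symmetric.

Under $\nu'$, the number $U_{j+1}$ is the deficit of $q$ given $\vy$. The number $D_{j+1}$ is the
deficit of $p$ given $\vz$. This is at most the deficit of $p$ given $(\vz,q)$, which carries the
same information as $(\vy,q)$. Let $\sigma(\vy)$ be the conditional probability of being kept.
The chain rule gives
\[
U_{j+1}+D_{j+1}\le\int\log\frac{\beta_j(p|\vy)\alpha_j(q|\vx)}{\sigma(\vy)}\,d\nu'
\le\int\log\big(\beta_j(p|\vy)\alpha_j(q|\vx)\big)\,d\nu'+\kappa_j .
\]
With $\nu$ in place of $\nu'$, the last integral would be $U_j+D_j$. By symmetry, one of its two
factors exceeds $\cL^{12}$ on discarded mass at least $\kappa_j/2-O(\cL^{-16})$. Using
\eqref{neg} twice, we get
\[
U_{j+1}+D_{j+1}\le U_j+D_j-(6-4)\kappa_j\log\cL+\kappa_j+O(\cL^{-2}).
\]
The deficits are nonnegative, so Lemma \ref{lem:start} yields
\begin{equation}\label{kappa}
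\sum_{j<J}\kappa_j\log\cL=o(1).
\end{equation}

\emph{The path.} Draw $(\vy_0,p)$ from $m_0$. At step $j$, draw $q_j$ with density
$\alpha_j(\cdot|\vx_j)$. If the resulting pair is kept, put $\vy_{j+1}=\vz$; otherwise discard the
path. Let $\mathbf P_j$ be the law of $(\vy_0,p,q_0,\dots,q_{j-1})$ on surviving paths. Under it,
$(\vy_j,p)$ has law $m_j$. The measure $\mathbf P_J$ has mass $1-o(1)$, and its normalization is
the law we want.

The vertex $\vx_{j+1}$ is the upper end of the edge determined by $(\vx_j,q_j)$. So, apart from
discarding, the lower path evolves without reference to $p$. Since $U_0=o(1)$, Pinsker's
inequality gives (i).

For (ii), define a second measure $\mathbf Q_j$, of mass at most $1$. Draw $\vy_0$ as before, and
draw $p$ uniformly and independently. Draw $q_i$ with density $\alpha_{i+1}(\cdot|\vy_i)$, and
move to the upper end of the edge of level $i+1$ determined by $(\vy_i,q_i)$. Discard the path if
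this density is undefined. Then
\[
f_j=\frac{d\mathbf P_j}{d\mathbf Q_j}=\beta_0(p|\vy_0)\prod_{i<j}
\frac{\alpha_i(q_i|\vx_i)}{\alpha_{i+1}(q_i|\vy_i)}
\]
on surviving paths. Put $A_j=\int\log f_j\,d\mathbf P_j$. Apply \eqref{neg}, for $f_j$ and for
$\alpha_j$, to the mass discarded at step $j$. This gives
\[
A_{j+1}\le A_j+U_j-U_{j+1}+4\kappa_j\log\cL+2\cL^{-2}.
\]
By \eqref{kappa}, $A_J\le D_0+U_0+o(1)=o(1)$. Pinsker's inequality now shows that
$\|\mathbf P_J-\mathbf Q_J\|=o(1)$, which proves (ii).
\end{proof}

\subsection{High Vertices Lie on Major Arcs}

Let $J=\lceil C_1\cL/\log P\rceil$, with $C_1$ large and fixed, and put $T=P^J$. Call a polynomial
\emph{tame} if its coefficients of degree $i$ are at most $X^{O(1)}T^{-i}$, with exponent
independent of $C_1$. Call it \emph{simple} if it has denominator $X^{o(1)}$. Both classes are
closed under inverses, products of bounded length, and the maps $V_a$ with $a\in\roi$,
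$|a|\le X^{O(1)}$. For large $C_1$, a tame simple polynomial is constant.

\begin{lemma}\label{lem:high}
If $(x,g\bL)\in S_J\cup S_{J+1}$, then $g=h\gamma$ with $h$ tame and $\gamma$ simple.
\end{lemma}

\begin{proof}
Let the level be $j$, and put $n=\lceil2\cL/\log P\rceil$. At least $\Delta^n/n!$ products $a$ of
$n$ primes send our vertex into $S_{j-n}$. They have density $X^{-o(1)}$ in the ball of radius
$(2P)^n$. Also $N_{j-n}=X^{o(1)}$. So some segment of a line $a+\Z$, of length $X^{o(1)}$, contains
more than $sN_{j-n}$ of them. The corresponding points $x/a$ lie in the window of any one of them.
By Lemma \ref{lem:lifts}(a), the segment contains distinct $a_1,\dots,a_s$ with
\[
V_{a_k}g=\epsilon_k(V_{a_1}g)\gamma_k,\qquad\gamma_k\in\bL .
\]
Here $\epsilon_k$ is bounded on that window, and is therefore tame.

Suppose inductively that $g=hg'\gamma$, with $h$ tame, $\gamma$ simple and $g'$ valued in $G_i$. Work
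modulo $G_{i+1}$, where $g'$ is central. Then $(V_{a_k}g')(V_{a_1}g')^{-1}=h_k\gamma_k'$, with $h_k$
tame and $\gamma_k'$ simple. The left side is trivial at $0$, so we may normalize
$h_k(0)=\gamma_k'(0)=1$. Modulo $G_i$, the polynomial $h_k$ is both tame and simple, hence trivial. So
both factors have values in $G_i$.

Let $\phi$ be the homogeneous part of degree $e\ge1$ of $g'$ modulo $G_{i+1}$. We have shown that
$V_{a_k}\phi-V_{a_1}\phi$ is tame plus simple. The polynomial $u\mapsto V_{a_1+u}\phi$ has degree
$e<s$ and leading coefficient $\phi$. Its divided difference at $e+1$ of the integers $a_k-a_1$ shows
that $\phi$ is tame plus simple. The constant term of $g'$ is bounded plus integral. Moving these
parts into $h$ and $\gamma$ leaves a polynomial with values in $G_{i+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:long}]
For $\vz=(x,g\bL)$ as in Lemma \ref{lem:high}, put
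\[
\Theta_\vz(u,n)=F\big(h(xu)\gamma(n)\Gamma\big).
\]
This is well defined: two decompositions have $h^{-1}h'$ tame and simple, hence constant. The function
$\Theta_\vz$ is $X^{O(1)}$-Lipschitz in $u$, and is a nilsequence of period $X^{o(1)}$ in $n$. It
satisfies $\Theta_\vz(n/x,n)=F(g(n)\Gamma)$, and $\Theta_{V_p\vz}(u,n)=\Theta_\vz(u,pn)$ when both sides
are defined.

Put $V_a(x,\Theta)=(x/a,\Theta(\cdot,a\,\cdot))$. Take the pair $(x,\Theta)$ attached to $\vy_J$ in
Proposition \ref{prop:ray}, apply $V_{q_0\cdots q_{J-1}}$, and let $\sigma$ be the law of the result.
Since $\vy_0\in S_1$, we have $\sigma$-almost surely
\begin{equation}\label{heavy}
\pm\re\E_{n\in I_x}\lambda(n)\Theta(n/x,n)>\theta,
\end{equation}
with a constant sign. Applying $V_p$ to the result gives a function of $(\vx_J,q_0,\dots,q_{J-1})$. So
(i) and (ii) imply
\[
\E_{p,p'\in\cP}\|V_p\sigma-V_{p'}\sigma\|=o(1).
\]

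Let $r$ be the least positive integer period of $\Theta$. At most $\cL$ primes of $\cP$ divide $r$. The
others preserve $r$ and the $(\roi/r)^\times$-orbit of $\Theta$. Disintegrate $\sigma$ over these orbits.
For some orbit, the conditional measure satisfies \eqref{heavy} and the last estimate, with the primes
dividing $r$ omitted. Choose $\Theta$ in this orbit. Lift the conditional measure through
$(x,v)\mapsto(x,\Theta(\cdot,\cdot/v))$, uniformly on fibers. The lifted measure $w$ satisfies
\eqref{invariant}, and \eqref{heavy} contradicts Proposition \ref{prop:major}.
\end{proof}

\section{Windows of Length $(\log X)^a$}\label{sec:short}

Fix $s\ge2$. In this section limits are taken along an ultrafilter, after all finite averages. A
\emph{region} is a set $\{n:|n||n^{-1}|\le C,\ X^{1/C}\le|n|\le X^C\}$ with $C$ fixed. Put
\[
\int u=\lim\frac1\cL\sum_n\frac{u(n)}{N(n)} .
\]
Let $\cA$ be the space of sequences of real functions on $\roi$ that are supported in a region and have
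all moments finite. Let $\cH$ be its $L^2$ completion. The local Gowers seminorms are
\[
\|u\|_{(a)}^{2^s}=\E_{h_i^0,h_i^1\in\cL^a\Omega}\int\prod_{\omega\in\{0,1\}^s}
u(n+h_1^{\omega_1}+\dots+h_s^{\omega_s}).
\]
They are bounded by the $L^{2^s}$ norm. By the Gowers--Cauchy--Schwarz inequality, the seminorm on a window
is at most the seminorm on any much smaller window. In particular they do not increase with $a$.

Let $W(n)=W_0(n/|n|,\log|n|/\cL)$ be supported in a region, with $W_0$ fixed and smooth and
$0\le W_0\le1$. Put $f=W\lambda$.

\begin{theorem}\label{th:short}
For every $a>0$ we have $\|f\|_{(a)}=0$.
\end{theorem}

\subsection{Structured Functions}

A bounded $\phi\in\cA$ is \emph{$a$-structured} if, for $x$ outside a set of $d^\times x$-measure $o(\cL)$,
it agrees on $x+\cL^a\Omega$ with a nilsequence of degree less than $s$, where $(G/\Gamma,F)$ comes from a
fixed finite list. These functions form an algebra which is closed under truncation. Let $\cZ_a$ be its
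closure in $\cH$, and let $\pi_a$ be the projection onto $\cZ_a$. These spaces decrease with $a$. For
$a<b$ put $\cH[a,b]=\cZ_a\ominus\cZ_b$.

The inverse theorem and its converse, applied on a grid of cubes, give the following for $a<b$.
\begin{itemize}
\item[(Z1)] For $u$ with a fixed bound and a fixed supporting region, $\|u\|_{(b)}\to0$ as
$\|\pi_au\|_2\to0$, uniformly in $a$ and $b$.
\item[(Z2)] If $\phi$ is $b$-structured and $\eps>0$, then
$|\langle u,\phi\rangle|\le\eps\|u\|_2+O_{\phi,\eps}(\|u\|_{(a)})$ for all $u\in\cA$.
\item[(Z3)] For $u\in\cA$ and $\eps>0$ there is an $a$-structured $\psi$ with
$\|\psi-\pi_au\|_2\le\eps$ and $\|u-\psi\|_{(b)}\le\eps$.
\end{itemize}
For (Z3), truncate $u$ to reduce to the bounded case. Approximate $\pi_au$ by a structured function, and cut
it down to the bound and the region of $u$. This brings it closer to $u$, hence to $\pi_au$. Then apply (Z1).

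The \emph{block} $(\theta_1,\theta_2)$ is the set $\cP$ of $p\in\fP$ with
$\cL^{\theta_1}\le|p|<\cL^{\theta_2}$, where $\tau$ and $0<\theta_1<\theta_2$ are fixed. Its mass is
$\asymp_\tau\log(\theta_2/\theta_1)$. Averages over blocks have weights proportional to $1/N(p)$. The
operators
\[
B\phi(n)=\E_{p\in\cP}\phi(pn),\qquad
B^*\phi(n)=\frac1{m(\cP)}\sum_{p\in\cP,\ p|n}\phi(n/p)
\]
preserve $\cA$ and are adjoint. If $\cP$ is a finite union of blocks, of mass $m\ge1$, the Tur\'an--Kubilius
inequality gives
\begin{equation}\label{TK}
\|B^*f+f\|_2\ll\tau+m^{-1/2}.
\end{equation}

\begin{lemma}\label{lem:iso}
Let $\phi\in\cA\cap\cZ_a$ for some $a>0$. If $p_1,\dots,p_j$ are drawn independently from any blocks, then
$\E\int\phi(p_1\cdots p_jn)^2=\int\phi^2$. In particular, every product of operators $B$ extends to a
contraction $\cZ_a\to\cH$.
\end{lemma}

\begin{proof}
The left side is $\int\phi^2w$, where $w(n)=\E\,N(p_1\cdots p_j)1_{p_1\cdots p_j|n}$. Consider a product of
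translates of $w$ by distinct shifts much smaller than all the primes. Terms in which two translates share a
prime vanish, and the other terms have mean $1+o(1)$. So the product has mean $1+o(1)$. Hence $w-1$, restricted
to a region, has zero $\|\cdot\|_{(b)}$ seminorm for small $b$. Since $\phi^2\in\cZ_a$, we can apply (Z2).
\end{proof}

\begin{lemma}\label{lem:restrict}
Let $B$ belong to the block $(\theta_1,\theta_2)$, and put $C_0=2^sd+1$. Let $\phi,\psi$ be $c$-structured.
Suppose that $b,c>C_0\theta_2$, or that $\phi=0$ and $b,c>\theta_2$. Then
\[
\|B\psi+B^*B\phi\|_{(b')}\le\|\psi+B^*\phi\|_{(b)}\qquad\text{for all }b'>b-\theta_1 .
\]
\end{lemma}

\begin{proof}
Expand $\|\psi+B^*\phi\|_{(b)}^{2^s}$ as an average over $\mathbf n=(n,h_1^0,\dots,h_s^1)\in\roi^{2s+1}$ and a
sum over the at most $2^s$ primes coming from $B^*$. The total weight is $O(1)$. Cut the range of $\mathbf n$
into cubes of side $\cL^{b_0}$, with $b_0$ slightly less than $\min(b,c)$. For each choice of primes, split
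further into residue classes modulo the product of their norms. On almost every piece the integrand is zero or
a nilsequence, and the rescaled piece has side at least $\cL^{\theta_2+\eps}$ for a fixed $\eps>0$.

By Lemma \ref{lem:generic}, for almost all $p\in\cP$ the average changes by $o(1)$ when we restrict to
$p\mid\mathbf n$. Before restricting we drop the terms in which $B^*$ uses the prime $p$; they have weight $o(1)$.
The restricted average is, up to $o(1)$, the Gowers average of $V_p\psi+B^*V_p\phi$ on the window $\cL^b\Omega/p$.
This window is much smaller than $\cL^{b'}\Omega$. Now average over $p$ and use the triangle inequality.
\end{proof}

\begin{lemma}\label{lem:bands}
Let $B$ belong to the block $(\theta_1,\theta_2)$, and let $0<\eps<\theta_1$.
\begin{itemize}
\item[(a)] If $a>\theta_2$, then $B\cZ_a\subset\cZ_{a-\theta_2}$ and
$B\cH[a,b]\subset\cH[a-\theta_2,b-\theta_1+\eps]$.
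\item[(b)] Let $a_0>C_0\theta_2$, and let $B^\dagger$ be the adjoint of $B\colon\cZ_{a_0}\to\cH$. If $a\ge a_0$,
then $B^\dagger\cZ_a\subset\cZ_{a+\theta_1-\eps}$ and $B^\dagger\cH[a,b]\subset\cH[a+\theta_1-\eps,b+\theta_2]$.
\item[(c)] On $\cZ_{a_0+\theta_2}$ we have $BB^\dagger=B^\dagger B$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) If $\phi$ is $a$-structured, then each $V_p\phi$ is $(a-\theta_2)$-structured. By random sampling, $B\phi$ is an
$L^2$ limit of finite averages of these. By (Z3), an element of $\cH[a,b]$ is a limit of $a$-structured functions
$\psi$ with $\|\psi\|_{(b+\eps/3)}\to0$. Apply Lemma \ref{lem:restrict} with $\phi=0$, and then (Z2).

(b) This is dual to (a): $B$ maps $\cH[a_0,a+\theta_1-\eps]$ into $\cZ_a^\perp$, and $\cZ_{b+\theta_2}$ into $\cZ_b$.

(c) We may assume that $\phi$ is structured, so that $B^\dagger\phi=\pi_{a_0}B^*\phi$. By (Z3), there are
$a_0$-structured $\psi\to-B^\dagger\phi$ with $\|\psi+B^*\phi\|_{(a_0+\theta_1/2)}\to0$. Lemma \ref{lem:restrict} and
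(Z2) give $\pi_{a_0}BB^\dagger\phi=B^\dagger B\phi$. Finally $BB^\dagger\phi\in\cZ_{a_0}$ by (a) and (b).
\end{proof}

\subsection{Extrapolation to Large Primes}

Lemma \ref{lem:bands} says nothing once the dilation exceeds the window. The next lemma lets us go further. Fix
$k\ge1$. For $\Psi\in\cZ_a$ and $0\le j\le100k$, put
\[
\Sigma_j(\Psi)=\E_{p_1,\dots,p_j\in\cP}\|V_{p_1\cdots p_j}B^{100k-j}\Psi\|_2^2 ,
\]
first for structured $\Psi$ and then by continuity. By Lemma \ref{lem:iso},
$\Sigma_j(\Psi)=\|B^{100k-j}\Psi\|_2^2$ whenever $a>(100k-j)\theta_2$. For $j=0$ this identity holds by definition.

\begin{lemma}\label{lem:extra}
There are real numbers $b_k,\dots,b_{2k}$, depending only on $k$, such that
\[
\Big|\Sigma_0(\Psi)-\sum_{j=k}^{2k}b_j\Sigma_j(\Psi)\Big|\le4^{-k}\|\Psi\|_2^2 .
\]
\end{lemma}

\begin{proof}
The vector $V_{p_1\cdots p_{100k}}\Psi$ is a symmetric function of independent, identically distributed variables. The
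number $\Sigma_j$ is the squared norm of its conditional expectation on $j$ of them. The Hoeffding decomposition gives
$\Sigma_j=\sum_i\binom ji\,e_i$ with all $e_i\ge0$.

Let $b_j$ be the Lagrange coefficients for evaluation at $0$ from the nodes $k,\dots,2k$. Then
$\sum|b_j|\le(4k)^k/k!\le(4e)^k$. The terms with $i\le k$ are reproduced exactly. For $i>k$ and $j\le2k$ we have
$\binom ji\le50^{-k}\binom{100k}i$. So the error is at most $(4e/50)^k\Sigma_{100k}$, and
$\Sigma_{100k}=\|\Psi\|_2^2$.
\end{proof}

\begin{prop}\label{prop:const}
The projection $\pi_af$ does not depend on $a>0$.
\end{prop}

\begin{proof}
Otherwise $\phi=(\pi_a-\pi_b)f\ne0$ for some $a<b$, where we may take $a$ to be a point of continuity of the monotone
function $c\mapsto\|\pi_cf\|_2$. We show that dilates of $\phi$ by primes of very different sizes are nearly orthogonal,
and conclude as in the criterion of K\'atai \cite{Katai}.

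The parameters are chosen in the following order. Put $a_0=a/2$ and fix a small $\eta>0$. Take $\tau$ and
$\theta^*<a_0/(2C_0)$ small. Take $\theta_*$ so small that the block $(\theta_*,\theta^*)$ has large mass. Take $I$ large,
and let $B_i$ belong to the block $(4^i\beta,2\cdot4^i\beta)$ for $1\le i\le I$, where $\beta=b+2$. Take $k$ large, with
$k\theta_*\ge4^{I+1}\beta$. Choose a polynomial $Q$ with
\[
\big|Q(u)-\max(u,2^{-1/200})^{-100k}\big|\le\eta\qquad(0\le u\le1).
\]
Finally, cut $(\theta_*,\theta^*)$ into blocks $(\theta,\theta+\eps)$, with $\eps$ small in terms of everything so far.

By \eqref{TK}, the operator $B$ of one of these narrow blocks satisfies
$-\langle B\phi,f\rangle\ge(1-\eta)\|\phi\|_2^2$. We have $B\phi\in\cH[a-\theta^*,b]$. By the choice of $a$, the
projection of $f$ to this space has norm at most $(1+\eta)\|\phi\|_2$. Hence $\|B\phi\|_2\ge(1-2\eta)\|\phi\|_2$.

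Let $T=B^\dagger B$, a positive contraction of $\cZ_{a_0}$, and put
\[
\Phi=(B^\dagger)^{100k}Q(T)\phi,\qquad\phi'=B^{100k}\Phi .
\]
Then $\|\Phi\|_2^2\ll2^k$. Each application of $T$ widens a band $\cH[\cdot,\cdot]$ by only $O(\eps)$, so Lemma
\ref{lem:bands}(c) applies at every stage. It gives $\phi'=T^{100k}Q(T)\phi$. The spectral measure of $\phi$ has mass
$O(\eta)$ below $2^{-1/200}$, so $\|\phi'-\phi\|_2\ll\eta^{1/2}$.

For $k\le j\le2k$, Lemma \ref{lem:bands} gives
\[
B^{100k-j}B_i\Phi\in\cH[\,j\theta-2\cdot4^i\beta-1,\ j\theta-4^i\beta+b+1\,].
\]
These bands have positive endpoints, and they are disjoint for different $i$. Let $B'=\sum c_iB_i$ be the operator of the
union of the $I$ large blocks, so that $\sum c_i=1$ and $c_i\ll_\tau1/I$. By orthogonality,
$\Sigma_j(B'\Phi)=\sum_ic_i^2\Sigma_j(B_i\Phi)$ for $k\le j\le2k$. Apply Lemma \ref{lem:extra} to both sides:
\[
\|B'\phi'\|_2^2=\sum_ic_i^2\|B_i\phi'\|_2^2+O(2^{-k})\ll_\tau I^{-1}+2^{-k}.
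\]
On the other hand, \eqref{TK} gives $-\langle B'\phi',f\rangle\ge\|\phi\|_2^2/2$ when $\eta$ and $\tau$ are small and $I$ is
large. For large $I$ and $k$ this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:short}]
We first show that $\|f\|_{(a)}\le\|f\|_{(b)}$ for all $a<b$. Let $\phi$ be the common value of the $\pi_cf$, and fix
$\eta>0$. For every block, $B\phi$ lies in every $\cZ_c$, so $\langle B\phi,\phi\rangle=\langle B\phi,f\rangle$. Apply
\eqref{TK} with small $\tau$ and a long block above $b$. As $B$ is a contraction, some block $(\theta,\theta+a/2)$ with
$\theta>b$ has $\|B\phi+\phi\|_2\le\eta$.

Choose a $(\theta+a)$-structured $\psi$ with $|\psi|\le1$ and $\|\psi-\phi\|_2\le\eta$, supported in the region of $f$. By
(Z1), $\|f-\psi\|_{(c)}\to0$ as $\eta\to0$, uniformly in $c$. The bounded function $\psi+B\psi$ has $L^2$ norm at most
$3\eta$. So, with errors that vanish as $\eta\to0$, Lemma \ref{lem:restrict} gives
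\[
\|f\|_{(a)}\approx\|B\psi\|_{(a)}\le\|\psi\|_{(\theta+3a/4)}\approx\|f\|_{(\theta+3a/4)}\le\|f\|_{(b)} .
\]

Thus $\|f\|_{(a)}$ is constant. Suppose that it is positive. By a diagonal argument, the Gowers average is $\gg1$ along a
subsequence on windows of size $H=\cL^b$, where $b\to\infty$ slowly. Apply the inverse theorem and choose $y$ by the
pigeonhole principle. This contradicts Theorem \ref{th:long}, with $|y|$ in the role of $X$.
\end{proof}

The sequence and the ultrafilter were arbitrary, so the Gowers averages in Theorem \ref{th:short} tend to $0$ as
$X\to\infty$.

\section{The Correlation Functions of $\lambda$ and $\mu$}\label{sec:corr}

\begin{theorem}[Main Theorem, second version]\label{main2}
Let $\rho$ be a periodic function on $\roi$, let $k\ge1$, and let $a_1,\dots,a_k\in\roi$ be distinct. Then
\[
\lim_{x\to\infty}\E^{\log}_{a\in B_x}\rho(a)\lambda(a+a_1)\cdots\lambda(a+a_k)=0 .
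\]
\end{theorem}

\begin{proof}
We may assume that $a_1=0$, and that $\rho$ is real, bounded by $1$ and periodic modulo $r_0$. The weight
$1_{B_X}(n)\|n\|^{-d}$ can be approximated in $\ell^1$, with arbitrarily small relative error, by multiples of the weights
$W(n)/N(n)$ of Section \ref{sec:short}. So let $n$ be random, with law proportional to $W(n)/N(n)$, and put
\[
C(b)=\E\,\rho(n)\prod_i\lambda(n+ba_i).
\]
Suppose that $|C(1)|\ge\delta>0$ along a sequence. For $p\in\fP$ with $|p|\le\cL$, multiplicativity gives
\begin{equation}\label{dilate}
\E\,N(p)1_{p|n}\,\rho(n)\prod_i\lambda(n+pa_i)=(-1)^kC(1)+O(\tau)+o(1).
\end{equation}
Fix $\tau$ small in terms of $\delta$.

\emph{Removing the divisibility.} We follow \cite{Tao,TT}. Let $\cP_m=\{p\in\fP:2^m\le|p|<2^{m+1}\}$, where
$\cL^c\le2^m\le\cL^{1/(2d)}$. Let $\mathbf Y_m$ be the residues of $n$ modulo the primes of $\cP_m$. Let $\mathbf X_m$ be the
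pattern of $(\rho,\lambda)$ on a lattice cube about $n$ of side $A2^m$, with $A$ a large fixed integer. Together these
variables take $X^{o(1)}$ values. Up to a negative power of $X$ in total variation, the residues are uniform and independent,
and the law of $n$ is invariant under shifts of size $\cL$. Subadditivity of Shannon entropy gives
\[
\mathrm H(\mathbf X_{m+1}|\mathbf Y_{\le m})\le2^d\big(\mathrm H(\mathbf X_m|\mathbf Y_{<m})-\mathrm I_m\big)+o(1),
\qquad\mathrm I_m=\mathrm I(\mathbf X_m;\mathbf Y_m|\mathbf Y_{<m}).
\]
Hence $\sum_m2^{-dm}\mathrm I_m\ll1$. We have $|\cP_m|\asymp2^{dm}/m$, and $\sum1/m$ is large when $c$ is small. So for any
fixed $\eps>0$ and a suitable fixed $c>0$, some $m$ has $\mathrm I_m\le\eps|\cP_m|$. Consider
\[
\E_{p\in\cP_m}\E_{|j|\le2^m}\big(N(p)1_{p|n+j}-1\big)\rho(n+j)\prod_i\lambda(n+j+pa_i).
\]
For a given value of $\mathbf X_m$ and uniform $\mathbf Y_m$, this is an average of $|\cP_m|$ independent, centered, bounded
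variables. Hoeffding's inequality and the variational formula for relative entropy show that its true expectation is
$O(\eps^{1/2})+o(1)$. With \eqref{dilate} and small $\eps$, we get
\begin{equation}\label{primes}
\E_{p\in\cP_m}C(p)^2\ge\delta^2/4 .
\end{equation}

\emph{Removing the primality.} Put $P=2^{m+1}$. Restrict $n$ to balls of radius $P$, and embed them in $\roi/\ell\roi$ for a
suitably large rational prime $\ell\asymp P$. The elements $a_2,\dots,a_k$ are invertible there. By $k$ applications of the
Cauchy--Schwarz inequality, the average of $C(b)$ against any bounded function on $|b|\le P$ is controlled by the mean $U^k$
norm of $\rho\lambda$ on these balls. This is $o(1)$ by Theorem \ref{th:short} with $a<c$, since $\rho$ is a finite sum of
linear phases. Hence $\E_{|b|\le P}C(b)^2=o(1)$.

Next write $C(b)^2$ as a correlation of $k$ bounded functions on $\roi^2$, and use the Cauchy--Schwarz inequality to remove all
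of them. For any weight $u$ with $\E|u|\ll1$, this gives
\[
\big|\E_{|b|\le P}u(b)C(b)^2\big|\ll\|u\|_{U^k(P\Omega)}+o(1).
\]
Let $\nu_z$ be the indicator of the elements with no prime ideal factor of norm at most $z$, divided by their density. Fix a
small $\kappa$ and a large $w$. Expand the Gowers norm of $\nu_{P^\kappa}-\nu_w$ and apply the fundamental lemma of the sieve.
The local factors are $1+O(N\fp^{-2})$, and those with $N\fp\le w$ are the same in every term. So
\[
\|\nu_{P^\kappa}-\nu_w\|_{U^k(P\Omega)}^{2^k}\ll e^{-c'/\kappa}+w^{-1}+o(1)
\]
for a fixed $c'>0$. The function $\nu_w$ is bounded, and $\nu_{P^\kappa}\gg\kappa\log P$ on $\cP_m$. Therefore
\[
\E_{p\in\cP_m}C(p)^2\ll_\tau\kappa^{-1}\big(e^{-c'/\kappa}+w^{-1}\big)^{2^{-k}}+o(1).
\]
Taking $\kappa$ small and then $w$ large contradicts \eqref{primes}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Part (i) is the case $\rho=1$. For (ii), it suffices to average the products $\prod_i\mu(a+a_i)^{e_i}$ with $e_i\in\{1,2\}$. If
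all $e_i=2$, the limit is given by $\Pi$, by \cite{CV} and partial summation. Otherwise the product equals
\[
\prod_i\mu^2(a+a_i)\prod_{e_i=1}\lambda(a+a_i).
\]
The elements divisible by some $\fp^2$ with $N\fp>z$ have upper density $O(1/z)$. So the first product agrees with a periodic
function outside a set of arbitrarily small density. By Theorem \ref{main2} the limit is $0$, which is also the mean under
$\Pi^\pm$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Both arguments are familiar over $\Z$; see \cite{Sarnak,Tao2,GKL}.

(i) Let $|f|\le1$ and $\eps>0$, and let $Q$ be a large cube in $\roi$. Since the entropy is zero, the vectors
$(f(T^hy'))_{h\in Q}$, $y'\in Y$, have an $\eps$-net in the supremum norm with $e^{o(|Q|)}$ elements. For each vector $v$ of the
net, Hoeffding's inequality gives
\[
\Pi^\pm\{z:|\E_{h\in Q}z(h)v_h|>\eps\}\le4e^{-\eps^2|Q|/4}.
\]
By the union bound and Theorem \ref{main1},
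\[
\limsup_{x\to\infty}\E^{\log}_{a\in B_x}\big|\E_{h\in Q}\mu(a+h)f(T^{a+h}y)\big|\le3\eps
\]
for large $Q$. The claim follows because logarithmic averages are asymptotically invariant under translation. The proof for
$\lambda$ is the same.

(ii) The Bernoulli measure is ergodic. So is $\Pi^\pm$, being a factor of the product of $\Pi$ with a Bernoulli measure. Let $u(a)$
be the indicator that a given pattern occurs at $a$, minus the measure of that pattern. For each cube $Q$,
\[
\frac1{\log X}\int_1^X\big|\E_{a\in B_x}u(a)\big|\frac{dx}x
\ll\E^{\log}_{a\in B_X}\big|\E_{h\in Q}u(a+h)\big|+o(1).
\]
By Theorem \ref{main1} and the mean ergodic theorem, the limit of the right side tends to $0$ as $Q$ grows. So
$\E_{a\in B_x}u(a)\to0$ outside a set of logarithmic density zero. There are countably many patterns, and a diagonal argument gives
one exceptional set for all of them.
\end{proof}

\begin{thebibliography}{99}

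\bibitem{CS} F.~Cellarosi and Ya.~G. Sinai.
Ergodic properties of square-free numbers.
{\em J. Eur. Math. Soc.}, 15:1343--1374, 2013.

\bibitem{CV} F.~Cellarosi and I.~Vinogradov.
Ergodic properties of $k$-free integers in number fields.
{\em J. Mod. Dyn.}, 7:461--488, 2013.

\bibitem{FH} N.~Frantzikinakis and B.~Host.
The logarithmic Sarnak conjecture for ergodic weights.
{\em Ann. of Math.}, 187:869--931, 2018.

\bibitem{GKL} A.~Gomilko, D.~Kwietniak, and M.~Lema\'nczyk.
Sarnak's conjecture implies the Chowla conjecture along a subsequence.
In {\em Lecture Notes in Math.} 2213. Springer, 2018.

\bibitem{GHS} A.~Granville, A.~J. Harper, and K.~Soundararajan.
A new proof of Hal\'asz's theorem, and its consequences.
{\em Compos. Math.}, 155:126--163, 2019.

\bibitem{GT1} B.~Green and T.~Tao.
Linear equations in primes.
{\em Ann. of Math.}, 171:1753--1850, 2010.

\bibitem{GT2} B.~Green and T.~Tao.
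The quantitative behaviour of polynomial orbits on nilmanifolds.
{\em Ann. of Math.}, 175:465--540, 2012. Erratum, 179:1175--1183, 2014.

\bibitem{GTZ} B.~Green, T.~Tao, and T.~Ziegler.
An inverse theorem for the Gowers $U^{s+1}[N]$-norm.
{\em Ann. of Math.}, 176:1231--1372, 2012.

\bibitem{Hecke} E.~Hecke.
Eine neue Art von Zetafunktionen und ihre Beziehungen zur Verteilung der Primzahlen II.
{\em Math. Z.}, 6:11--51, 1920.

\bibitem{IK} H.~Iwaniec and E.~Kowalski.
{\em Analytic number theory}. Amer. Math. Soc., 2004.

\bibitem{Katai} I.~K\'atai.
A remark on a theorem of H.~Daboussi.
{\em Acta Math. Hungar.}, 47:223--225, 1986.

\bibitem{MR} K.~Matom\"aki and M.~Radziwi\l\l.
Multiplicative functions in short intervals.
{\em Ann. of Math.}, 183:1015--1056, 2016.

\bibitem{MRT} K.~Matom\"aki, M.~Radziwi\l\l, and T.~Tao.
Fourier uniformity of bounded multiplicative functions in short intervals on average.
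{\em Invent. Math.}, 220:1--58, 2020.

\bibitem{MRTTZ} K.~Matom\"aki, M.~Radziwi\l\l, T.~Tao, J.~Ter\"av\"ainen, and T.~Ziegler.
Higher uniformity of bounded multiplicative functions in short intervals on average.
{\em Ann. of Math.}, 197:739--857, 2023.

\bibitem{MSTT} K.~Matom\"aki, X.~Shao, T.~Tao, and J.~Ter\"av\"ainen.
Higher uniformity of arithmetic functions in short intervals I. All intervals.
{\em Forum Math. Pi}, 11:e29, 2023.

\bibitem{OpenAI} OpenAI.
Ordinary two-point correlations of multiplicative functions.
Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem{Pilatte} C.~Pilatte.
Improved bounds for the Fourier uniformity conjecture. arXiv:2604.26564.

\bibitem{Sarnak} P.~Sarnak.
Three lectures on the M\"obius function, randomness and dynamics.
Lecture notes, Institute for Advanced Study.

\bibitem{Sun} W.~Sun.
Sarnak's conjecture for nilsequences on arbitrary number fields and applications.
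arXiv:1902.09712.

\bibitem{Tao} T.~Tao.
The logarithmically averaged Chowla and Elliott conjectures for two-point correlations.
{\em Forum Math. Pi}, 4:e8, 2016.

\bibitem{Tao2} T.~Tao.
Equivalence of the logarithmically averaged Chowla and Sarnak conjectures.
arXiv:1605.04628.

\bibitem{TT} T.~Tao and J.~Ter\"av\"ainen.
Odd order cases of the logarithmically averaged Chowla conjecture.
{\em J. Th\'eor. Nombres Bordeaux}, 30:997--1015, 2018.

\bibitem{Walsh1} M.~N. Walsh.
Phase relations and pyramids. arXiv:2304.09792.

\bibitem{Walsh2} M.~N. Walsh.
Stability under scaling in the local phases of multiplicative functions.
arXiv:2310.07873.

\end{thebibliography}
\end{document}
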